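\documentclass[12pt]{amsart}

\usepackage{amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}{Lemma}[section]

\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title{On the Waring--Goldbach problem for large exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P32, 11P05, 11P55, 11L15.}

\begin{abstract}
Using the sharp $\ell^p$-improving inequality for $k$th powers recently announced by Huang and Yu, we show that the function $H(k)$ in the Waring--Goldbach problem satisfies
$$H(k)\le 44k(\log k\log\log k)^{1/2}$$
for large $k$. From the same inequality we deduce the expected asymptotic formula for sums of $4k\log k+O(k)$ $k$th powers of primes.
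\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be a natural number. For a prime $p$ with $p^\theta\|k$, put $\gamma=\theta+2$ if $p=2$ and $k$ is even, and $\gamma=\theta+1$ in all other cases. Let $K(k)$ be the product of the numbers $p^\gamma$ over the primes with $(p-1)|k$. The $k$th power of any prime exceeding $k+1$ is then congruent to $1$ modulo $K(k)$. The Waring--Goldbach problem asks for the least integer $s=H(k)$ such that
\begin{equation}\label{1.1}
p_1^k+\dots+p_s^k=n
\end{equation}
is soluble in primes for all large $n\equiv s\pmod{K(k)}$.

Hua \cite{Hua} proved that $H(k)\le(4+o(1))k\log k$. Kumchev and Wooley \cite{KW1,KW2} sharpened the lower order terms, and with the aid of the theorem of Bourgain, Demeter and Guth \cite{BDG} they arrived at the bound
\begin{equation}\label{1.2}
H(k)\le(4k-2)\log k-(2\log2-1)k-3
\end{equation}
for large $k$. In Waring's problem, Chow and Dietmann \cite{CD} have now shown that $O(k)$ summands suffice (see also Davidson \cite{Dav}). Their argument requires variables with many prime factors, and so does not apply to \eqref{1.1}.

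In place of factorisation we use an estimate for the averages
\[
A_XF(n)=X^{-1}\sum_{1\le x\le X}F(n-x^k)\qquad(F:\Z\to\mathbb C).
\]
This estimate was conjectured by Han, Kova\v c, Lacey, Madrid and Yang \cite{HKLMY}, and the sharp bounds for $A_X$ have been announced in a preprint of Huang and Yu \cite{HY}. We need only the following form.

\begin{theoremA}
Let $k\ge4$ and $1\le q\le r\le\infty$, and suppose that
\[
k(1/q-1/r)\le\min\{1/q,\,1-1/r\}.
\]
Then for each $\eps>0$ one has $\|A_XF\|_{\ell^r(\Z)}\ll X^{-k(1/q-1/r)+\eps}\|F\|_{\ell^q(\Z)}$.
\end{theoremA}

Our main conclusion lowers the order of magnitude in \eqref{1.2}.

\begin{theorem}\label{th1}
For all sufficiently large $k$, one has $H(k)\le44k(\log k\log\log k)^{1/2}$.
\end{theorem}

With $k+5$ more variables than appear in \eqref{1.2}, a much simpler argument yields an asymptotic formula for the number $R_s(n)$ of solutions of \eqref{1.1}. Methods based on \cite{BDG} need about $k^2$ variables for this purpose. Write
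\[
\mathfrak S_s(n)=\sum_{q=1}^\infty\ \sum_{\substack{a=1\\(a,q)=1}}^q\Biggl(\frac1{\varphi(q)}\sum_{\substack{x=1\\(x,q)=1}}^qe(ax^k/q)\Biggr)^{s}e(-an/q),
\]
where $e(z)=e^{2\pi{\rm i}z}$.

\begin{theorem}\label{th2}
Let $k\ge4$ and $s\ge(4k-2)\log k+(2-2\log2)k+2$. Then, as $n\to\infty$,
\[
R_s(n)=\frac{\Gamma(1/k)^s}{\Gamma(s/k)}\bigl(\mathfrak S_s(n)+o(1)\bigr)\frac{n^{s/k-1}}{(\log n)^s}.
\]
\end{theorem}

Both theorems depend on Theorem A. The preprint \cite{HY} is very recent and we have not verified its proof, so a reader who does not wish to rely on it should regard them as conditional on the inequality displayed in Theorem A. No other unpublished result is used. Theorem \ref{th1} falls short of the expected bound $H(k)\ll k$, which we have not been able to prove.

The main task in proving Theorem \ref{th1} is to find many distinct sums of few $k$th powers of primes. We start from a fixed collection of summands and adjoin further ones singly, each time selecting the size of the new prime so as to secure rapid growth. In \S4 we show that, if no size is suitable, then much Fourier mass lies at frequencies where the exponential sums of all the available sizes are simultaneously large. This is ruled out in \S3. There we take a set of such frequencies and pass repeatedly to a set of its differences. By Theorem A, the cardinality is nearly squared at each step. Each new set forces cancellation in a sum over primes of a different size, and these savings accumulate. The necessary estimates are collected in \S2, and the circle method is applied in \S5.

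Several ingredients have antecedents. Lemma \ref{lem2.3} is an application of the Hal\'asz--Montgomery method \cite{Mon}, and is an archimedean analogue of the fibre estimate of Chow and Dietmann \cite[\S3]{CD}. Lemma \ref{lem2.4} is a simultaneous version of the familiar fact that many differences of large frequencies are again large (see \cite[\S4.6]{TV}). The deletion procedure in Lemma \ref{lem4.1} is of the kind used in Christ's method of refinements \cite{Chr}, and the final use of a dense set of sums goes back to Vinogradov and Hua.

Statements involving $\eps$ are asserted for every $\eps>0$. Implicit constants may depend on $k$, $\eps$ and other fixed parameters, except in estimates involving $k$ alone, where they are absolute. The numbers $X$ and $P$ are large in terms of all such parameters. An arc is an interval in $\mathbb R/\Z$. We write $*$ for convolution, and $\widehat F(\alpha)=\sum_xF(x)e(\alpha x)$. Norms and inner products are taken with respect to counting measure unless we say otherwise.

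\section{Auxiliary estimates for exponential sums}
Put
\[
f(\alpha;X)=\sum_{X<x\le2X}e(\alpha x^k),
\]
and let $\mu_X$ be the uniform probability measure on the $k$th powers of the primes in $(X,2X]$. Each atom of $\mu_X$ has mass $O(X^{-1}\log X)$. For $W\ge1$, define
\[
\cL(X,W)=\{\alpha\in\mathbb R/\Z:|\widehat\mu_X(\alpha)|\ge1/W\}.
\]
All of the estimates in this section are uniform in $W$. The first two are our only applications of Theorem A.

\begin{lemma}\label{lem2.1}
Let $w$ be a natural number, and put $\Delta=k(1-1/k)^w$. Then
\[
\int_0^1|f(\alpha;X)|^{2w}\dd\alpha\ll X^{2w-k+\Delta+\eps}.
\]
Moreover, the set $\cL(X,W)$ can be covered by $O(W^{2w}X^{\Delta+\eps})$ arcs of length $X^{-k}$.
\end{lemma}

\begin{proof}
Define $q_0,\dots,q_w$ by $1-1/q_i=\frac12(1-1/k)^{w-i}$. Then $q_w=2$, and
\[
k(1/q_{i-1}-1/q_i)=1-1/q_i\le\tfrac12\le1/q_{i-1}\qquad(1\le i\le w).
\]
Let $F$ be the unit mass at $0$. By $w$ applications of Theorem A, we obtain
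\[
\|A_{2X}^wF\|_2\ll X^{-k(1/q_0-1/2)+\eps}=X^{(\Delta-k)/2+\eps}.
\]
The first assertion follows by orthogonality, and in the same way one has $\int_0^1|\widehat\mu_X|^{2w}\dd\alpha\ll X^{\Delta-k+\eps}$. Now take a maximal $X^{-k}$-separated subset $\{\alpha_1,\dots,\alpha_R\}$ of $\cL(X,W)$. Since $\widehat\mu_X^{\,w}$ is a trigonometric polynomial of degree $O(X^k)$, the large sieve inequality gives
\[
RW^{-2w}\le\sum_{i=1}^R|\widehat\mu_X(\alpha_i)|^{2w}\ll X^k\int_0^1|\widehat\mu_X(\alpha)|^{2w}\dd\alpha\ll X^{\Delta+\eps}.
\]
By maximality, $2R$ arcs of length $X^{-k}$ suffice to cover $\cL(X,W)$.
\end{proof}

Henceforth we write $Q=\lceil P^k\rceil$ and $\mathbb G=Q^{-1}\Z/\Z$. When $\Omega\subseteq\mathbb G$, let $E(\Omega)$ be the number of solutions of $\alpha_1-\alpha_2=\alpha_3-\alpha_4$ with $\alpha_i\in\Omega$. Note that $E(\Omega)$ is unaltered by translating $\Omega$.

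\begin{lemma}\label{lem2.2}
If $\Omega\subseteq\mathbb G\cap\cL(P,W)$, then $E(\Omega)\ll P^\eps W^{4k}|\Omega|^2$.
\end{lemma}

\begin{proof}
For a function $F$ of period $Q$, write $\|F\|_{(q)}^q=Q^{-1}\sum_{x=1}^Q|F(x)|^q$. We apply Theorem A to the restriction of $|F|$ to $[-(2P)^k,Q]$. As $Q\asymp P^k$, this shows that
\[
\|F*\mu_P\|_{(r)}\ll P^\eps\|F\|_{(q)}
\]
for each pair $q,r$ permitted there. Put $1/q_i=\frac12(1-1/k)^i$. Then
\[
k(1/q_{i-1}-1/q_i)=1/q_{i-1}\le\tfrac12\le1-1/q_i\qquad(i\ge1),
\]
while $q_0=2$ and $q_k>4$. Hence $\|F*\mu_P^{*k}\|_{(4)}\ll P^\eps\|F\|_{(2)}$. Take
\[
F(x)=\sum_{\alpha\in\Omega}\widehat\mu_P(\alpha)^{-k}e(-\alpha x).
\]
Then $\|F\|_{(2)}^2\le W^{2k}|\Omega|$. Also $F*\mu_P^{*k}(x)=\sum_{\alpha\in\Omega}e(-\alpha x)$, so that $\|F*\mu_P^{*k}\|_{(4)}^4=E(\Omega)$.
\end{proof}

Within a short arc, the large values are much sparser than Lemma \ref{lem2.1} indicates.

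\begin{lemma}\label{lem2.3}
Let $M$ be an integer with $4\le M<k$, and suppose that $W\le X^{1/(6M^2)}$. Then the part of $\cL(X,W)$ lying in any arc of length $X^{M-k}$ can be covered by $O(W^2X^\eps)$ arcs of length $X^{-k}$.
\end{lemma}

\begin{proof}
We first show that, when $T=|\beta|X^k$ satisfies $1\le T\le X^M$, one has
\begin{equation}\label{2.1}
f(\beta;X)\ll X/T+X^{1-1/(2M^2)}.
\end{equation}
For $T\le X/(k2^k)$ this follows from the Kusmin--Landau inequality. Otherwise there is an integer $d$ with $3\le d\le M+1$ and $X^{-2}\ll TX^{-d}\le X^{-1}$. On $[X,2X]$ the $d$th derivative of $\beta x^k$ has constant sign and order of magnitude $\lambda=TX^{-d}$. Heath-Brown's derivative estimate \cite[Theorem 1]{HB} therefore gives
\[
f(\beta;X)\ll X^{1+\eps}\Bigl(\lambda^{\frac1{d(d-1)}}+X^{-\frac1{d(d-1)}}+X^{-\frac2{d(d-1)}}\lambda^{-\frac2{d^2(d-1)}}\Bigr)\ll X^{1-\frac2{3d(d-1)}+\eps}.
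\]
Since $d(d-1)\le\frac54M^2$, the bound \eqref{2.1} follows.

Let $\alpha_1,\dots,\alpha_R$ be a maximal $X^{-k}$-separated collection of points of $\cL(X,W)$ in the given arc. For suitable $c_i$ of modulus $1$, one has
\[
R/W\le\sum_x\mu_X(x)\Bigl|\sum_{i=1}^Rc_ie(\alpha_ix)\Bigr|.
\]
Apply Cauchy's inequality, and extend the sum to the $k$th powers of all integers in $(X,2X]$. By \eqref{2.1}, we obtain
\[
\frac{R^2}{W^2}\ll\frac{\log X}X\sum_{i,j}|f(\alpha_i-\alpha_j;X)|\ll R(\log X)^2+R^2X^{-1/(2M^2)}\log X.
\]
The last term is $o(R^2/W^2)$, and so $R\ll W^2(\log X)^2$.
\end{proof}

Our final estimate allows us to pass to differences while retaining a separate lower bound for each of several exponential sums.

\begin{lemma}\label{lem2.4}
Let $\xi_1,\dots,\xi_N$ be finitely supported probability measures on $\Z$, and let $\beta_1,\dots,\beta_N\in\mathbb G$. Suppose that $\Omega\subseteq\mathbb G$, and that $|\widehat\xi_l(\alpha-\beta_l)|\ge1/W_l$ for $\alpha\in\Omega$ and $1\le l\le N$. Then there are at least $\frac12(W_1\cdots W_N)^{-4}|\Omega|^2$ pairs $(\alpha,\alpha')\in\Omega^2$ for which
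\[
|\widehat\xi_l(\alpha-\alpha')|\ge(2N)^{-1/2}W_l^{-2}\qquad(1\le l\le N).
\]
\end{lemma}

\begin{proof}
Consider the matrices, indexed by $\Omega$, with entries
\[
C_l(\alpha,\alpha')=\frac{|\widehat\xi_l(\alpha-\alpha')|^2}{|\widehat\xi_l(\alpha-\beta_l)|^2\,|\widehat\xi_l(\alpha'-\beta_l)|^2}\in[0,W_l^4].
\]
Let $x$ and $y$ be independent, each with distribution $\xi_l$. The random variables
\[
Z_\alpha=e((\alpha-\beta_l)(x-y))\,|\widehat\xi_l(\alpha-\beta_l)|^{-2}
\]
have mean $1$, and $Z_\alpha\overline{Z_{\alpha'}}$ has mean $C_l(\alpha,\alpha')$. Thus both $C_l$ and the covariance matrix with entries $C_l(\alpha,\alpha')-1$ are positive semidefinite.

For $I\subseteq\{1,\dots,N\}$, put
\[
S(I)=\sum_{\alpha,\alpha'\in\Omega}\ \prod_{l\in I}C_l(\alpha,\alpha').
\]
By Schur's theorem, an entrywise product of positive semidefinite matrices is positive semidefinite, and so the sum of its entries is non-negative. Hence $S(I\cup\{l\})\ge S(I)$. Writing $S=S(\{1,\dots,N\})$, we see that $S(I)\le S$ for every $I$, and in particular $S\ge S(\emptyset)=|\Omega|^2$. It follows also that, for each $l$, the pairs with $C_l(\alpha,\alpha')<1/(2N)$ contribute at most $S/(2N)$ to $S$. The pairs with $C_l(\alpha,\alpha')\ge1/(2N)$ for every $l$ therefore contribute at least $\frac12|\Omega|^2$. Each such pair has the required property, and contributes at most $(W_1\cdots W_N)^4$.
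\end{proof}

\section{Simultaneous large values}
In this section and the next we suppose that $k$ is sufficiently large. Put $\Lambda=\log k$, and define
\begin{gather*}
M=\lceil\Lambda^4\rceil,\qquad b=\lceil k/M\rceil,\qquad m_0=\lceil2\Lambda/\log2\rceil,\qquad J=bm_0,\\
L=\lceil5(\Lambda\log\Lambda)^{1/2}\rceil,\qquad w=\lceil10k\log\Lambda\rceil,
\end{gather*}
and
\begin{equation}\label{3.1}
t=2kL+4L+2w,\qquad u=4L+\lceil2w/L\rceil.
\end{equation}
We note that
\begin{equation}\label{3.2}
J\ll k\Lambda^{-3},\qquad L\le\Lambda,\qquad(1-1/k)^w\le\Lambda^{-10}.
\end{equation}
For $0\le j\le J$, write
\[
X_j=P^{2^{-j/b}}\qquad\text{and}\qquad\nu_j=\mu_{X_j}.
\]
The fixed collection of summands mentioned in the introduction is described by the probability measure
\[
\omega=\nu_0^{*t}*\nu_b^{*u}*\nu_{2b}^{*u}*\dots*\nu_{m_0b}^{*u}.
\]

\begin{lemma}\label{lem3.1}
Let $0\le m\le m_0$ and $V,W\ge1$. When $m\ge1$, suppose that $V\le X_{bm}^{1/(6M^2)}$. Let $\Omega$ be a subset of $\mathbb G\cap\cL(X_{bm},W)$ that lies in $\cL(X_j,V)$ for $0\le j\le J$. Then
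\[
|\Omega|\ll V^{2J}W^{2w}P^{2^{-m}k\Lambda^{-10}+\eps}.
\]
\end{lemma}

\begin{proof}
Let $N_j$ be the least number of arcs of length $X_j^{-k}$ that cover $\Omega$. Then $|\Omega|\ll N_0$. Since $k(1-2^{-1/b})\le k/b\le M$, one has $X_{j+1}^{-k}\le X_j^{M-k}$. Lemma \ref{lem2.3} therefore shows that $N_j\ll V^2P^\eps N_{j+1}$ for $0\le j<bm$. Finally, it follows from Lemma \ref{lem2.1} and \eqref{3.2} that $N_{bm}\ll W^{2w}P^{2^{-m}k\Lambda^{-10}+\eps}$.
\end{proof}

For $\kappa>0$, define
\[
\cS(\kappa)=\{\alpha\in\mathbb G:|\widehat\nu_j(\alpha)|\ge P^{-\kappa}\text{ for }0\le j\le J\}.
\]

\begin{lemma}\label{lem3.2}
Fix $\kappa\ge k^{-2}$. Then, uniformly for $\beta\in\mathbb G$, one has
\[
\sum_{\alpha\in\cS(\kappa)}|\widehat\omega(\alpha-\beta)|\ll P^{k\kappa/(3\Lambda)}.
\]
\end{lemma}

\begin{proof}
Those $\alpha$ for which $|\widehat\nu_{bm}(\alpha-\beta)|<P^{-k}$ for some $m$ contribute $O(1)$. We divide the others into $O(P^\eps)$ non-empty classes, such that to each class $\Omega_0$ there correspond non-negative numbers $v_0,\dots,v_{m_0}$ with
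\[
P^{-v_m}\le|\widehat\nu_{bm}(\alpha-\beta)|\le2P^{-v_m}\qquad(\alpha\in\Omega_0,\ 0\le m\le m_0).
\]
Put $v=v_1+\dots+v_{m_0}$. On $\Omega_0$ one has $\widehat\omega(\alpha-\beta)\ll P^{-tv_0-uv}$, and so it suffices to prove that
\begin{equation}\label{3.3}
|\Omega_0|\ll P^{tv_0+uv+k\kappa/(4\Lambda)+\eps}.
\end{equation}

Write
\[
\Theta=4(J+1)\kappa+4(v_0+v)+2kv_0.
\]
We construct sets $\Omega_1,\dots,\Omega_L\subseteq\mathbb G$ with the properties that
\begin{equation}\label{3.4}
|\widehat\nu_j(\alpha)|\gg P^{-2^i\kappa}\quad\text{and}\quad|\widehat\nu_{bm}(\alpha)|\gg P^{-2^iv_m}\qquad(\alpha\in\Omega_i)
\end{equation}
for all $j$ and $m$, and that
\begin{equation}\label{3.5}
|\Omega_i|\gg\bigl(|\Omega_0|P^{-i\Theta}\bigr)^{2^i}P^{-\eps}.
\end{equation}
These statements hold for $i=0$, provided that $\widehat\nu_{bm}(\alpha)$ is replaced by $\widehat\nu_{bm}(\alpha-\beta)$ in the second bound of \eqref{3.4}. Given $\Omega_i$, we apply Lemma \ref{lem2.4} to these $J+m_0+2$ lower bounds. It supplies a set $\mathcal G\subseteq\Omega_i^2$ with
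\[
|\mathcal G|\gg|\Omega_i|^2P^{-2^{i+2}((J+1)\kappa+v_0+v)},
\]
such that $\Omega_{i+1}=\{\alpha-\alpha':(\alpha,\alpha')\in\mathcal G\}$ satisfies \eqref{3.4} with $i+1$ in place of $i$. Lemma \ref{lem2.2}, applied to $\Omega_i$ when $i\ge1$ and to $\Omega_0-\beta$ when $i=0$, gives
\[
E(\Omega_i)\ll P^{2^{i+2}kv_0+\eps}|\Omega_i|^2.
\]
By Cauchy's inequality, therefore,
\[
|\Omega_{i+1}|\ge|\mathcal G|^2/E(\Omega_i)\gg|\Omega_i|^2P^{-2^{i+1}\Theta-\eps},
\]
and \eqref{3.5} follows by induction.

We next bound $|\Omega_i|$ from above. Let $m_1$ be the integer, possibly negative, for which
\[
7M^2\kappa\le2^{-m_1}<14M^2\kappa.
\]
Since $\kappa\ge k^{-2}$, one has $m_1\le m_0$. For $1\le i\le L$, put $m(i)=\max\{m_1-i,0\}$. Then $2^{-m(i)}\le2^i\cdot14M^2\kappa$ in all cases, and when $m(i)\ge1$ one has $P^{2^i\kappa}\le X_{bm(i)}^{1/(7M^2)}$. In view of \eqref{3.4}, we may thus apply Lemma \ref{lem3.1} with $m=m(i)$, $V\asymp P^{2^i\kappa}$ and $W\asymp P^{2^iv_{m(i)}}$. This yields
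\[
|\Omega_i|\ll P^{2^i(2J\kappa+2wv_{m(i)}+14kM^2\Lambda^{-10}\kappa)+\eps}.
\]
On comparing this with \eqref{3.5}, we deduce that
\[
|\Omega_0|\ll P^{L\Theta+2J\kappa+2wv_{m(i)}+14kM^2\Lambda^{-10}\kappa+\eps}\qquad(1\le i\le L).
\]
The positive values among $m(1),\dots,m(L)$ are distinct, so that $v_{m(i)}\le v_0+v/L$ for some $i$. Recalling \eqref{3.1}, we conclude that $|\Omega_0|\ll P^{tv_0+uv+C\kappa+\eps}$, where
\[
C=4L(J+1)+2J+14kM^2\Lambda^{-10}.
\]
By \eqref{3.2} one has $C\ll k\Lambda^{-2}$. Since $k$ is large, this establishes \eqref{3.3}.
\end{proof}

\section{A dense set of sums of powers of primes}
We now regard all measures as functions on $\Z/Q\Z$, which does not affect their Fourier transforms on $\mathbb G$. The next lemma shows that one further summand reduces the exponent $D$ below by a factor $1-\Lambda/k$. The corresponding factor in the classical method of diminishing ranges is $1-1/k$.

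\begin{lemma}\label{lem4.1}
Fix $D\ge1/k$ and $\eta>0$, and put $\kappa=\Lambda D/k$ and $\delta=\eta/(4J+4)$. Let $\rho$ be a probability measure on $\Z/Q\Z$, and suppose that the function $\phi$ satisfies
\[
0\le\phi\le\omega*\rho,\qquad\|\phi\|_1\ge\eta,\qquad\|\phi\|_\infty\le P^D/Q.
\]
Then, provided that $P$ is large in terms of $k$, $D$ and $\eta$, there exist an index $j$ with $0\le j\le J$ and a function $\phi'$ such that
\[
0\le\phi'\le\omega*\rho*\nu_j,\qquad\|\phi'\|_1\ge\delta,\qquad\|\phi'\|_\infty\le P^{D-\kappa}/Q.
\]
\end{lemma}

\begin{proof}
Put $B=P^{D-\kappa}/Q$ and $\mathcal F_j=\{x:\phi*\nu_j(x)>B\}$, so that $|\mathcal F_j|\le1/B$. If for some $j$ the restriction of $\phi*\nu_j$ to the complement of $\mathcal F_j$ has mass at least $\delta$, then we may take this restriction for $\phi'$. We assume that there is no such $j$, and derive a contradiction.

Let $\pi_j$ be the distribution of $x-y$, where $x$ and $y$ are independent with distribution $\nu_j$. Thus $\pi_j$ is symmetric, and $\widehat\pi_j=|\widehat\nu_j|^2$. Put $c=\delta/4$. Beginning with $h=\phi$, we repeat the following operation for as long as possible. If there exist $x$ and $j$ with $h(x)>0$ and $h*\pi_j(x)<cB$, then we choose one such pair, assign $x$ to a set $\mathcal R_j$, and replace $h(x)$ by $0$.

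Let $\phi_j$ be the restriction of $\phi$ to $\mathcal R_j$ at the end of this process, and put $a_j=\|\phi_j\|_1$. By considering the member of each pair $x,y$ that was deleted first, one sees that
\[
\|\phi_j*\nu_j\|_2^2=\sum_{x,y\in\mathcal R_j}\phi(x)\phi(y)\pi_j(x-y)\le2cBa_j.
\]
If $a_j>2\delta$, then $\phi_j*\nu_j$ has mass at least $a_j/2$ on $\mathcal F_j$. Cauchy's inequality then gives $\|\phi_j*\nu_j\|_2^2\ge Ba_j^2/4$, whence $a_j\le8c=2\delta$. Thus $a_j\le2\delta$ for every $j$. The final function $h$ consequently satisfies $\|h\|_1\ge\eta/2$, and $h*\pi_j\ge cB$ on the support of $h$. Since $h\le P^\kappa B$, we have the pointwise inequalities
\begin{equation}\label{4.1}
h*\pi_j\ge cP^{-\kappa}h\qquad(0\le j\le J).
\end{equation}

Put $g=h*\nu_0*\dots*\nu_J$, and let $g_j$ be the same convolution with $\nu_j$ omitted. Let $\Pi_j$ be the convolution of the measures $\pi_i$ with $i\ne j$. Then $\|g\|_2^2=\langle h*\pi_j,h*\Pi_j\rangle$ and $\|g_j\|_2^2=\langle h,h*\Pi_j\rangle$. All of these functions are non-negative, so \eqref{4.1} gives
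\begin{equation}\label{4.2}
\|g\|_2^2\ge cP^{-\kappa}\|g_j\|_2^2\qquad(0\le j\le J).
\end{equation}
Repeated use of \eqref{4.1} shows also that $h*\Pi_0\ge(cP^{-\kappa})^Jh$. By \eqref{3.2} one has $(J+1)\kappa\le D/3$, and hence
\begin{equation}\label{4.3}
\|g\|_2^2\ge(cP^{-\kappa})^J\langle h*\pi_0,h\rangle\ge(cP^{-\kappa})^JcB\eta/2\gg P^{2D/3}/Q.
\end{equation}
By Parseval's identity and \eqref{4.2}, those $\alpha\in\mathbb G$ with $|\widehat\nu_j(\alpha)|<P^{-\kappa}$ contribute at most
\[
P^{-2\kappa}Q\|g_j\|_2^2\le c^{-1}P^{-\kappa}Q\|g\|_2^2
\]
to the sum $\sum_{\alpha\in\mathbb G}|\widehat g(\alpha)|^2=Q\|g\|_2^2$. Summing over $j$ and applying \eqref{4.3}, we find that
\begin{equation}\label{4.4}
Z=\sum_{\alpha\in\cS(\kappa)}|\widehat g(\alpha)|^2\gg P^{2D/3}.
\end{equation}

On the other hand, one has $Z=\sum_xg(x)\Phi(x)$, where
\[
\Phi(x)=\sum_{\alpha\in\cS(\kappa)}\overline{\widehat g(\alpha)}\,e(\alpha x).
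\]
The function $g$ is bounded above by the probability measure $\psi=\omega*\rho*\nu_0*\dots*\nu_J$, and $|\widehat\psi|\le|\widehat\omega|$. Cauchy's inequality therefore yields
\[
Z^2\le\sum_x\psi(x)|\Phi(x)|^2\le\sum_{\alpha,\beta\in\cS(\kappa)}|\widehat g(\alpha)\widehat g(\beta)\widehat\omega(\alpha-\beta)|\le Z\max_{\beta\in\mathbb G}\sum_{\alpha\in\cS(\kappa)}|\widehat\omega(\alpha-\beta)|.
\]
Since $\kappa\ge k^{-2}$, it follows from Lemma \ref{lem3.2} that $Z\ll P^{k\kappa/(3\Lambda)}=P^{D/3}$. This contradicts \eqref{4.4}.
\end{proof}

\begin{lemma}\label{lem4.2}
There is a natural number $s_0\le t+m_0u+3k$, depending only on $k$, such that $\gg P^{k-1/k}$ distinct integers are sums of $s_0$ $k$th powers of primes from $(X_J,2P]$.
\end{lemma}

\begin{proof}
Put $D_i=(k+1)(1-\Lambda/k)^i$, and let $r$ be the least integer with $D_r\le1/k$. Since $D_{3k}\le(k+1)k^{-3}$, one has $r\le3k$. The hypotheses of Lemma \ref{lem4.1} hold with $D=D_0$ and $\eta=1$ when $\phi=\omega$ and $\rho$ is the unit mass at $0$. After $r$ applications of that lemma we obtain indices $j_1,\dots,j_r$ and a function $\phi$ with
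\[
0\le\phi\le\omega*\nu_{j_1}*\dots*\nu_{j_r},\qquad\|\phi\|_1\gg1,\qquad\|\phi\|_\infty\le P^{1/k}/Q.
\]
The support of $\phi$ consists of $\gg P^{k-1/k}$ residue classes modulo $Q$. Each of these contains a sum of $s_0=t+m_0u+r$ $k$th powers of primes from $(X_J,2P]$.
\end{proof}

\section{The upper bound for $H(k)$}
Let $k\ge4$, let $n$ be large, and write $Y=n^{1/k}$ and $\sigma=1/(k(k-1))$. Put
\[
F(\alpha)=\sum_{1\le x\le Y}e(\alpha x^k)\qquad\text{and}\qquad G(\alpha)=\sum_{p\le Y}e(\alpha p^k).
\]
It follows from \cite[Lemma 2.1]{KW2} that, for each $\alpha$, either $f(\alpha;X)\ll X^{1-\sigma+\eps}$, or else
\[
f(\alpha;X)\ll q^{-1/k}X(1+X^k|\alpha-a/q|)^{-1}
\]
for some reduced fraction $a/q$. Thus there is a set $\mathfrak N\subseteq[0,1]$, depending on $X$, such that
\begin{equation}\label{5.1}
\sup_{\alpha\in[0,1]\setminus\mathfrak N}|f(\alpha;X)|\ll X^{1-\sigma+\eps}\qquad\text{and}\qquad\int_{\mathfrak N}|f(\alpha;X)|^{2l}\dd\alpha\ll X^{2l-k}\quad(l>k).
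\end{equation}
We use the circle method in the following classical form.

\begin{lemma}\label{lem5.1}
Let $l$ and $s$ be natural numbers with $s>\max\{2l,3k\}$. Let $\cU$ be a non-empty set of integers in $[0,n/4]$, put $U(\alpha)=\sum_{y\in\cU}e(\alpha y)$, and suppose that
\begin{equation}\label{5.2}
\int_0^1|F(\alpha)|^{2l}|U(\alpha)|^2\dd\alpha\ll Y^{2l-k}|\cU|^2.
\end{equation}
Then
\[
\sum_{y,z\in\cU}R_s(n-y-z)=\frac{\Gamma(1/k)^s}{\Gamma(s/k)}\sum_{y,z\in\cU}\bigl(\mathfrak S_s(n-y-z)+o(1)\bigr)\frac{(n-y-z)^{s/k-1}}{(\log n)^s}.
\]
Moreover, one has $\mathfrak S_s(m)\gg1$ whenever $m\equiv s\pmod{K(k)}$.
\end{lemma}

\begin{proof}
Let $A$ be a sufficiently large constant. Let $\mathfrak M$ be the union of the arcs $|\alpha-a/q|\le(\log Y)^AY^{-k}$ with $(a,q)=1$ and $q\le(\log Y)^A$, and let $\mathfrak m$ be its complement. The standard major arc analysis (see \cite[Chapter VII]{Hua}) shows that, uniformly for $n/2\le m\le n$,
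\[
\int_{\mathfrak M}G(\alpha)^se(-\alpha m)\dd\alpha=\frac{\Gamma(1/k)^s}{\Gamma(s/k)}\bigl(\mathfrak S_s(m)+o(1)\bigr)\frac{m^{s/k-1}}{(\log n)^s}.
\]
The lower bound for the singular series is \cite[Theorem 12]{Hua}. On $\mathfrak m$ one has $G(\alpha)\ll Y(\log Y)^{-s-1}$, by \cite[Theorem 10]{Hua}. By orthogonality, the integral in \eqref{5.2} does not increase when $F$ is replaced by $G$. Hence
\[
\int_{\mathfrak m}|G(\alpha)|^s|U(\alpha)|^2\dd\alpha\ll Y^{s-k}(\log Y)^{-s-1}|\cU|^2.
\]
The sum to be evaluated equals $\int_0^1G(\alpha)^sU(\alpha)^2e(-\alpha n)\dd\alpha$, and the lemma follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th2}]
Put $l_0=\lceil(k-\frac12)\log(k^2/2)\rceil$ and $l=l_0+k-1$. Since $\log(k/(k-1))>1/(k-\frac12)$, one has
\[
k(1-1/k)^{l_0}<2/k=2(k-1)\sigma.
\]
Thus \eqref{5.1} and Lemma \ref{lem2.1} give
\[
\int_0^1|f(\alpha;X)|^{2l}\dd\alpha\ll X^{2l-k}+X^{2(k-1)(1-\sigma)+\eps}\int_0^1|f(\alpha;X)|^{2l_0}\dd\alpha\ll X^{2l-k}.
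\]
By a dyadic dissection and Minkowski's inequality, the estimate \eqref{5.2} holds with $\cU=\{0\}$. Finally,
\[
2l+1<(4k-2)\log k+(2-2\log2)k+1+\log2<s,
\]
and $s>3k$. The theorem now follows from Lemma \ref{lem5.1}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th1}]
Let $k$ be large, take $s_0$ from Lemma \ref{lem4.2}, and suppose that $n\equiv2s_0+4k+1\pmod{K(k)}$. Define $P$ by $s_0(2P)^k=n/4$, so that $P\asymp Y$, and let $\cU$ be the set of sums described in Lemma \ref{lem4.2}. Then $\cU\subseteq[0,n/4]$ and $|\cU|\gg Y^{k-1/k}$. Since $X_J>k+1$ for large $n$, every member of $\cU$ is congruent to $s_0$ modulo $K(k)$.

By \eqref{5.1} and Parseval's identity, one has
\[
\int_0^1|f(\alpha;X)|^{4k}|U(\alpha)|^2\dd\alpha\ll X^{3k}|\cU|^2+X^{4k(1-\sigma)+\eps}|\cU|.
\]
A dyadic dissection and Minkowski's inequality give the same bound with $F(\alpha)$ in place of $f(\alpha;X)$ and $Y$ in place of $X$. As $4k\sigma>1/k$, the estimate \eqref{5.2} holds with $l=2k$. We apply Lemma \ref{lem5.1} with $s=4k+1$. For all $y,z\in\cU$ one has $n-y-z\equiv4k+1\pmod{K(k)}$, and so $R_{4k+1}(n-y-z)>0$ for some $y,z\in\cU$ once $n$ is large. Consequently
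\[
H(k)\le2s_0+4k+1\le2t+2m_0u+10k+1.
\]
It follows from \eqref{3.1} that, as $k\to\infty$,
\[
t=(10+o(1))k(\Lambda\log\Lambda)^{1/2}\qquad\text{and}\qquad m_0u=\Bigl(\frac8{\log2}+o(1)\Bigr)k(\Lambda\log\Lambda)^{1/2}.
\]
Since $20+16/\log2<44$, we conclude that $H(k)\le44k(\log k\log\log k)^{1/2}$ for all sufficiently large $k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{CD} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, preprint, arXiv:2611.29821.

\bibitem{Chr} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998), no. 19, 1033--1048.

\bibitem{Dav} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, preprint, arXiv:2611.38306.

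\bibitem{HKLMY} R. Han, V. Kova\v c, M. T. Lacey, J. Madrid and F. Yang, \emph{Improving estimates for discrete polynomial averages}, J. Fourier Anal. Appl. \textbf{26} (2020), Paper No. 42.

\bibitem{HB} D. R. Heath-Brown, \emph{A new $k$th derivative estimate for exponential sums via Vinogradov's mean value}, Proc. Steklov Inst. Math. \textbf{296} (2017), 88--103.

\bibitem{Hua} L. K. Hua, \emph{Additive theory of prime numbers}, American Mathematical Society, Providence, RI, 1965.

\bibitem{HY} L. Huang and Y. Yu, \emph{Sharp discrete fractional integrals and improving estimates for averages along higher powers}, preprint, arXiv:2612.32825.

\bibitem{KW1} A. V. Kumchev and T. D. Wooley, \emph{On the Waring--Goldbach problem for eighth and higher powers}, J. London Math. Soc. (2) \textbf{93} (2016), 811--824.

\bibitem{KW2} A. V. Kumchev and T. D. Wooley, \emph{On the Waring--Goldbach problem for seventh and higher powers}, Monatsh. Math. \textbf{183} (2017), 303--310.

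\bibitem{Mon} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Mathematics, vol. 227, Springer, Berlin, 1971.

\bibitem{TV} T. Tao and V. H. Vu, \emph{Additive combinatorics}, Cambridge University Press, Cambridge, 2006.

\end{thebibliography}

\end{document}
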